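# Finite endomorphisms of isolated singularities and Siegel domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify, in every dimension, the normal isolated singularities $(X,x_0)$ that carry a non-invertible finite holomorphic germ $f$ which is unramified outside $x_0$. They are exactly the cusps of quotients of Siegel domains by rational groups of affine transformations, and $f$ is always analytically conjugate to an affine map. The first dynamical degree of $f$ is $(\deg f)^{1/\dim X}$. In dimension two we obtain normal forms for non-invertible finite germs on cusps, which settle a question of Gignac and Ruggiero.

## Introduction

Let $(X,x_0)$ be a normal isolated singularity of dimension $n\ge2$, and let $f\colon(X,x_0)\to(X,x_0)$ be a finite holomorphic germ of degree $e\ge2$. Few singularities carry such a germ. Finding them, and putting the germs in normal form, is a basic problem of local dynamics on singular spaces. We call $f$ *unramified* if it is a local biholomorphism outside $x_0$. By purity of the branch locus, this means that its Jacobian divisor $R_f$ vanishes.

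For surfaces the singularities were found by Wahl [Wa] and Favre [Fa]. If $R_f\neq0$, then $X$ is a quotient singularity. If $R_f=0$, it is a finite quotient of a simple elliptic singularity or of a cusp. Gignac and Ruggiero [GR] used this list to describe the action of $f$ on valuations, and showed that cusps give the only obstruction to algebraic stability. They ended by asking for the analytic classification of finite germs on cusps.

In higher dimensions, the known results bound the discrepancies of $X$. Boucksom, de Fernex and Favre [BdFF] proved that a $\mathbb Q$-Gorenstein $X$ is log canonical, and is klt unless $f$ is unramified. Zhang [Zh] removed the $\mathbb Q$-Gorenstein hypothesis in the unramified case, and Broustet and Höring [BH] studied non-isolated singularities. Log canonical singularities are not classified when $n\geq 3$, so the method used for surfaces stops here. Cones over abelian varieties and the cusps of Tsuchihashi [Ts] carry unramified germs, see [BdFF].

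We solve the unramified case in all dimensions. The models come from Siegel domains
$$D=\{(z,w)\in\mathbb C^m\times\mathbb C^g:\ \operatorname{Im}z-Q(w,w)\in\mathcal C\},$$
where $\mathcal C\subset\mathbb R^m$ is a convex cone, not necessarily homogeneous, and $Q$ is Hermitian. A *Siegel cusp* is a singularity obtained by adding one point at infinity to $\Gamma\backslash D$, for a suitable group $\Gamma$ of affine maps. Precise definitions are in §1.

**Theorem A.** *A normal isolated singularity of dimension $n\ge2$ carries a non-invertible unramified finite germ if and only if it is a rational Siegel cusp.*

In particular, the link of such a singularity is aspherical. Theorem A is a local counterpart of the structure theorems for polarized endomorphisms of Calabi–Yau varieties and pairs [NZ, GKP, MYY]. Its proof also gives normal forms.

**Theorem B.** *Let $f\colon(X,x_0)\to(X,x_0)$ be a non-invertible unramified finite germ. The identification of $(X,x_0)$ with the cusp of $\Gamma\backslash D$ can be chosen so that $f$ is induced by an affine automorphism $F$ of $D$ with $F\Gamma F^{-1}\subset\Gamma$.*

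The next result concerns the attraction rates $c(f^k,v)=v(f^{k*}\mathfrak m)$. Here $\mathfrak m$ is the maximal ideal at $x_0$, and $v$ is a centered semivaluation with $v(\mathfrak m)=1$.

**Theorem C.** *Let $f$ be as in Theorem B, of degree $e$, and set $\lambda=e^{1/n}$. There is a constant $C$ such that $C^{-1}\lambda^k\le c(f^k,v)\le C\lambda^k$ for all $k$ and $v$. In particular, the first dynamical degree of $f$ is $e^{1/n}$.*

In dimension three the classification reads as follows. From dimension four on, the two types can be mixed (§6.1).

**Theorem D.** *An isolated normal threefold singularity with a non-invertible unramified finite germ has a finite cover, unramified outside the singular point, which is a cone over an abelian surface or a Tsuchihashi cusp.*

Finally, consider the surface cusp attached to a lattice $\mathfrak a$ in a real quadratic field and a totally positive unit $\varepsilon\neq1$ with $\varepsilon\mathfrak a=\mathfrak a$. Set $T=(\varepsilon-1)^{-1}\mathfrak a/\mathfrak a$, a finite group. If $\alpha$ is totally positive, $\alpha\mathfrak a\subset\mathfrak a$ and $b\in T$, then $z\mapsto\alpha z+b$ induces a finite germ $f_{\alpha,b}$. The last question of [GR] asks whether every finite germ preserving the orientation of the circle of valuations is conjugate to some $f_{\alpha,0}$.

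**Theorem E.** *A non-invertible finite germ $f$ on this cusp that preserves the orientation of the circle is analytically conjugate to some $f_{\alpha,b}$. It is conjugate to a germ $f_{\beta,0}$ if and only if $b\in(\alpha-1)T$. This condition can fail, but some iterate $f^k$ is always conjugate to $f_{\alpha^k,0}$.*

Our proofs use neither the minimal model program nor the log canonicity of $X$. We first prove Theorem C, using the Jacobian formula in the spirit of [Fa, BdFF, GR]. We then pass to the universal cover of $X\setminus\{x_0\}$ and enlarge it to a manifold $\Omega$ on which $f$ lifts to an automorphism $F$. Theorem C gives a Green function, and this shows that $\Omega$ is Kobayashi hyperbolic.

Let $\Gamma$ be the local fundamental group. The groups $F^{-k}\Gamma F^k$ accumulate on a nilpotent Lie group $N$ of automorphisms of $\Omega$. This step was suggested by the theory of expanding maps [Gr] and by Frankel's rescaling method [Fr].

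The decisive estimate is that the $k$-th lattice so obtained in $N$ has no nonzero vector much shorter than $\lambda^{-k}$. Its covolume is of order $\lambda^{-kn}$, and Minkowski's theorem then determines the structure of $N$ and of its orbits. A theorem of Vey [Ve] produces the cone.

We describe the models in §1 and prove Theorem C in §2. The manifold $\Omega$ is constructed in §3 and the group $N$ in §4. Theorems A and B are proved in §5. In §6 we prove Theorems D and E and comment on the ramified case, which is not treated here.

## 1. Siegel domains and their cusps

We will use the following facts of Malcev theory [Ra, Ch. II], [CG, Ch. 5]. Let $\Lambda$ be a lattice in a simply connected nilpotent Lie group with Lie algebra $\mathfrak n$. Then $\Lambda$ meets the center in a lattice. The $\mathbb Z$-span $\mathfrak L'$ of $\log\Lambda$ is a lattice in $\mathfrak n$. For every sufficiently divisible integer $q$, the lattice $\mathfrak L=q\mathfrak L'$ satisfies
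$$\mathfrak L\subset\log\Lambda,\qquad[\mathfrak L,\mathfrak L]\subset\mathfrak L.\tag{1.1}$$

### 1.1. Siegel domains

A reference for this subsection is [PS]. Let $V$ be a real vector space of dimension $m\ge1$ and $W$ a complex vector space of dimension $g\ge0$. Let $Q\colon W\times W\to V_{\mathbb C}$ be a Hermitian map, linear in the first variable. The affine maps
$$(a,b)\cdot(z,w)=\big(z+a+2iQ(w,b)+iQ(b,b),\ w+b\big),\qquad(a,b)\in V\times W,$$
form a nilpotent group $N(Q)$, with law
$$(a,b)(a',b')=(a+a'+2\operatorname{Im}Q(b,b'),\ b+b').$$
We identify $N(Q)$ with its Lie algebra, in which $V$ is central and $[b,b']=4\operatorname{Im}Q(b,b')$. The action on $V_{\mathbb C}\times W$ is free, and its orbits are the fibers of
$$y(z,w)=\operatorname{Im}z-Q(w,w)\in V.$$

Let $\mathcal C\subset V$ be a nonempty open convex cone containing no line. If $Q(w,w)\in\overline{\mathcal C}\setminus\{0\}$ for all $w\ne0$, then $D=\{y\in\mathcal C\}$ is a *Siegel domain* of type $(m,g)$. In this case $V$ is the center of $N=N(Q)$.

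Let $L$ be the group of pairs $l=(l_V,l_W)\in GL(V)\times GL(W)$ such that $l_V\mathcal C=\mathcal C$ and $l_VQ(w,w)=Q(l_Ww,l_Ww)$. The group $N\rtimes L$ acts on $D$ by affine automorphisms. The dilations $\delta_t(z,w)=(t^2z,tw)$, $t>0$, are central in $L$.

The *height* is the function
$$h(y)=\Big(\int_{\mathcal C^*}\exp(-\langle\xi,y\rangle)\,d\xi\Big)^{-1/m}$$
on $\mathcal C$, where $\mathcal C^*$ is the dual cone. We also view it as an $N$-invariant function on $D$. It satisfies $h\circ l=|\det l_V|^{1/m}h$.

### 1.2. Siegel cusps

Let $\Gamma\subset N\rtimes L$ be a discrete subgroup acting freely on $D$, such that $\Lambda=\Gamma\cap N$ is a lattice in $N$. Then $\Gamma$ normalizes the lattice $\Lambda\cap V$ of $V$, so it preserves $h$. Let $N_{\mathbb Q}$ be the $\mathbb Q$-span of $\Lambda$ in $V\times W$.

**Definition 1.1.** We call $\Gamma$ a *cusp group* if $\Gamma\backslash\{h=1\}$ is compact. It is *rational* if moreover
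$$N_{\mathbb Q}=(N_{\mathbb Q}\cap V)\times(N_{\mathbb Q}\cap W)\quad\text{and}\quad\Gamma\subset N_{\mathbb Q}\cdot L.$$
A normal isolated singularity $(X,x_0)$ is a *(rational) Siegel cusp* if a punctured neighborhood of $x_0$ is biholomorphic to $\Gamma\backslash\{h>s\}$, for some (rational) cusp group $\Gamma$ and some $s>0$, in such a way that $x\to x_0$ corresponds to $h\to\infty$.

One implication of Theorem A is elementary.

**Proposition 1.2.** *Every rational Siegel cusp carries a non-invertible unramified finite germ.*

*Proof.* The group $\Gamma$ acts freely and cocompactly on the connected manifold $\{h=1\}$, so it is finitely generated. For a generator $\gamma=(a,b)l$ and an integer $k\ge2$,
$$\delta_k\gamma\delta_k^{-1}\gamma^{-1}=\big((k^2-1)a,\ (k-1)b\big).$$
By rationality and (1.1), these elements lie in $\Lambda$ when $k-1$ is sufficiently divisible. Then $\delta_k\Gamma\delta_k^{-1}$ is a subgroup of $\Gamma$, of index $k^{2m+2g}$. So $\delta_k$ induces a self-covering of $\Gamma\backslash D$ of this degree. It multiplies $h$ by $k^2$, and it extends across $x_0$ by normality. ∎

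## 2. Attraction rates

Until the end of §5, $f$ is an unramified finite germ of degree $e\ge2$, and $\lambda=e^{1/n}$. We write $R=\mathcal O_{X,x_0}$. A star denotes the removal of $x_0$, as in $X^*=X\setminus\{x_0\}$. The letter $C$ denotes constants that may change from line to line.

In this section a *valuation* is a divisorial valuation centered at $x_0$, not necessarily normalized, and $f_*v=v\circ f^*$. For $\phi\in R$ set
$$\operatorname{ord}(\phi)=\inf_v\,v(\phi)/v(\mathfrak m).$$
By Izumi's theorem [Iz], every valuation satisfies $v\le C_v\operatorname{ord}$. By a theorem of Rees [Re], $\operatorname{ord}$ is bounded on $\mathfrak m\setminus\mathfrak m^2$.

### 2.1. Log discrepancy

We do not assume that $X$ is $\mathbb Q$-Gorenstein, so we use an envelope as in [BdFF]. Let $\sigma$ be a nonzero germ of holomorphic $r$-canonical form on $X^*$, with $r\geq1$. For an exceptional prime divisor $E$ on a resolution, set $a_\sigma(\operatorname{ord}_E)=1+\operatorname{ord}_E(\sigma)/r$. Extend $a_\sigma$ to all valuations by homogeneity, and put
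$$A(v)=\inf_{r,\sigma}a_\sigma(v).$$

**Lemma 2.1.** *We have $A(f_*v)=A(v)$ for every valuation $v$.*

*Proof.* The ramification formula gives $a_{f^*\sigma}(v)=a_\sigma(f_*v)$, so $A(v)\le A(f_*v)$.

Conversely, let $\sigma$ be $r$-canonical. Since $f$ is unramified, the elementary symmetric functions of $\sigma$ along the fibers of $f$ are holomorphic $ir$-canonical forms $s_i$ on $X^*$. They satisfy
$$\sigma^e-(f^*s_1)\sigma^{e-1}+\dots\pm f^*s_e=0.$$
Hence $a_\sigma(v)\ge\min_{s_i\ne0}a_{f^*s_i}(v)\ge A(f_*v)$. ∎

The next lemma is a uniform Izumi inequality. Compare [Li] for the klt case.

**Lemma 2.2.** *There is a constant $C_0$ such that $v\le C_0\max\{A(v),v(\mathfrak m)\}\operatorname{ord}$ for every valuation $v$.*

*Proof.* Fix a projective log resolution $\pi\colon Y\to X$ of $\mathfrak m$ that is an isomorphism over $X^*$. Let $E_i$ be its exceptional primes and $A_Y$ the log discrepancy on $Y$.

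Choose finitely many anticanonical sections $\xi_j$ on $X^*$ without common zero. Viewed as meromorphic sections on $Y$, they satisfy $\min_jv(\xi_j)\le Cv(\mathfrak m)$. If $\sigma$ is $r$-canonical, then $\sigma\xi_j^r\in R$. Therefore $A(v)\ge A_Y(v)-Cv(\mathfrak m)$.

Let $y$ be a point of the center of $v$ on $Y$. By [JM, Prop. 5.10],
$$v(\phi)\le A_Y(v)\operatorname{mult}_y(\phi\circ\pi).$$
Write $\operatorname{div}(\phi\circ\pi)=\sum b_jE_j+Z$, where $Z$ has no exceptional component. Izumi's theorem gives $b_j\le C\operatorname{ord}(\phi)$. If $y\in E_i$, the effective divisor $Z|_{E_i}$ is linearly equivalent to $-\sum b_jE_j|_{E_i}$. Its degree in a fixed projective embedding of $E_i$ is thus at most $C\operatorname{ord}(\phi)$, and this degree bounds $\operatorname{mult}_yZ$. So $\operatorname{mult}_y(\phi\circ\pi)\le C\operatorname{ord}(\phi)$. ∎

### 2.2. Uniform growth

Let $c_k$ and $\ell_k$ be the infimum and the supremum of $v(f^{k*}\mathfrak m)/v(\mathfrak m)$ over all valuations. Both are attained on a common log resolution of the two ideals. The resulting inequalities are relations of integral dependence, so they also hold for semivaluations. Theorem C therefore follows from the next proposition.

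**Proposition 2.3.** *We have $c_k\le\lambda^k\le\ell_k\le C_0^2c_k$ for all $k$.*

*Proof.* The multiplicity of the ideal $(f^{k*}\mathfrak m)R$ is $e^k$ times that of $\mathfrak m$. Multiplicity is monotone and depends only on the integral closure, so $c_k^n\le e^k\le\ell_k^n$.

We next show that the nondecreasing sequence $c_k$ is unbounded. Suppose it is bounded, and fix a valuation $v$. The valuations $v_k=f^k_*v$ satisfy $v_k(\mathfrak m)\le C_vc_k$ and $A(v_k)=A(v)$. By Lemma 2.2, $v_k\le C\operatorname{ord}$ with $C$ independent of $k$.

Since $e\ge2$, the map $f^*$ is not invertible on $\mathfrak m/\mathfrak m^2$. Given $q\geq 2$, the Fitting decomposition of $f^*$ on $\mathfrak m/\mathfrak m^q$ gives $\phi\in\mathfrak m\setminus\mathfrak m^2$ and $k$ with $f^{k*}\phi\in\mathfrak m^q$. Then
$$q\,v(\mathfrak m)\le v_k(\phi)\le C\operatorname{ord}(\phi).$$
For large $q$ this contradicts the theorem of Rees. So $c_k\to\infty$.

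Now fix $k$, and put $v'=f^j_*v$ with $j$ large. Every valuation $u$ with $f^k_*u=v'$ satisfies
$$A(u)=A(v')=A(v),\qquad u(\mathfrak m)\ge v'(\mathfrak m)/\ell_k\ge c_jv(\mathfrak m)/\ell_k.$$
For $j$ large, Lemma 2.2 thus gives $v'\le C_0v'(\mathfrak m)\operatorname{ord}$, and $u\le C_0u(\mathfrak m)\operatorname{ord}$ for all such $u$. In particular $v'(\mathfrak m)=u(f^{k*}\mathfrak m)\le C_0c_ku(\mathfrak m)$.

Let $\phi\in\mathfrak m$. By normality, its characteristic polynomial over $f^{k*}R$ has coefficients $f^{k*}a_i$ with $a_i\in R$. Up to sign, $f^{k*}a_i$ is the $i$-th elementary symmetric function of the conjugates of $\phi$. Hence
$$v'(a_i)\ge i\min_uu(\phi)\ge\frac{i\,v'(\mathfrak m)}{C_0c_k},\qquad\text{so}\qquad\operatorname{ord}(a_i)\ge\frac{i}{C_0^2c_k}.$$
For an arbitrary valuation $u'$, the characteristic equation now gives
$$u'(\phi)\ge\min_i\frac{u'(f^{k*}a_i)}{i}\ge\frac{u'(f^{k*}\mathfrak m)}{C_0^2c_k}.$$
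This holds for all $\phi\in\mathfrak m$, so $\ell_k\le C_0^2c_k$. ∎

## 3. The basin of attraction and its universal cover

### 3.1. Construction of the basin

By Proposition 2.3 and the theorem of Rees, $f^*$ is nilpotent on $\mathfrak m/\mathfrak m^2$. Embed $(X,x_0)$ in $(\mathbb C^d,0)$ with $d=\dim\mathfrak m/\mathfrak m^2$. Choose a Hermitian norm for which $\|f(x)\|\le\|x\|/2$ near $0$. In a small representative of $X$, put
$$U=\{\|x\|<r\},\qquad U_1=\{\|f(x)\|<r\}.$$
For small $r$, the set $U_1$ is relatively compact, $U\Subset U_1$, and $f\colon U_1^*\to U^*$ is a connected covering of degree $e$. Moreover, the norm has no critical point on $U^*$. We rescale so that $r=1$.

Decreasing $r$ does not change the homotopy type of $U^*$ or of $U_1^*$, and both families shrink to $0$. Interlacing them shows that $U^*\subset U_1^*$ is a homotopy equivalence. Let $\Gamma$ be the common fundamental group and $\widetilde U\subset\widetilde U_1$ the universal covers. Then $f$ lifts to a biholomorphism $F\colon\widetilde U_1\to\widetilde U$. It satisfies $F\gamma=\theta(\gamma)F$, where $\theta\colon\Gamma\to\Gamma$ is injective with image of index $e$.

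Let $\Omega$ be the direct limit of the open embeddings $F\colon\widetilde U_1\to\widetilde U_1$. It is a simply connected complex manifold, $F$ extends to an automorphism of $\Omega$, and
$$\Omega=\bigcup_{k\ge0}F^{-k}(\widetilde U).$$
Let $\gamma\in\Gamma$ act on $F^{-k}(\widetilde U)$ by $F^{-k}\theta^k(\gamma)F^k$. This defines a free, properly discontinuous action on $\Omega$. Write $p\colon\Omega\to M=\Gamma\backslash\Omega$ for the quotient. The manifold $M$ contains $U_1^*$, and $f$ extends to a covering $M\to M$ of degree $e$, all of whose orbits tend to $0$.

With $K=\overline U_1\setminus U$, we have
$$\Omega=\bigcup_{k\in\mathbb Z}F^k(p^{-1}K).\tag{3.1}$$
In particular, the group generated by $\Gamma$ and $F$ acts cocompactly on $\Omega$.

### 3.2. The Green function

Put $t_k(x)=\lambda^{-k}\log\|f^k(x)\|$ and $t=t_0$. By Proposition 2.3 there are constants $a,\delta>0$ such that, near $0$,
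$$a\,t-O(1)\le t_k\le\delta\,t+O(1).\tag{3.2}$$
The error terms depend on $k$ a priori, and our task is to make them uniform. We use a form of the Schwarz lemma.

**Lemma 3.1.** *There is a constant $C$ such that every negative plurisubharmonic (psh) function $\psi$ on $U^*$ with $\psi\le t+O(1)$ near $0$ satisfies $\psi\le t+C$.*

*Proof.* Choose a linear projection $\varpi\colon\mathbb C^d\to\mathbb C^n$ such that $\|\varpi(x)\|$ is comparable to $\|x\|$ on $X$ near $0$. It restricts to a finite map from a small neighborhood $U'\Subset U$ of $0$ onto a ball of some radius $r'$. On the preimage of a punctured line through $0$, the function $\psi-\log\|\varpi\|$ is subharmonic, and it is bounded above near $0$. By the maximum principle it is at most $-\log r'$. This gives the bound on $U'$. Outside $U'$ the function $t$ is bounded. ∎

**Proposition 3.2.** *There is a constant $C$ such that $a\,t-C\le t_k\le\delta\,t+C$ on $U^*$ for all $k$.*

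*Proof.* The upper bound is Lemma 3.1 applied to $t_k/\delta$.

For the lower bound, fix $k$. Put $b=1+\max_{\overline U_1}t$ and $C_1=ab+1$. We construct negative psh functions $\psi_k,\dots,\psi_0$ on $U^*$ with $\psi_j\le t_j+O(1)$ near $0$, starting from $\psi_k=a\,t$. Given $\psi_j$, set
$$\psi_j'=\begin{cases}\max\{\psi_j-C_1,\ a(t-b)\}&\text{on }U^*,\\ a(t-b)&\text{on }U_1\setminus U.\end{cases}$$
The second term of the maximum dominates near $\partial U$, so $\psi_j'$ is a negative psh function on $U_1^*$. By (3.2), $\psi_j'\le t_j+O(1)$ near $0$. Define
$$\psi_{j-1}(x')=\lambda\max_{f(x)=x'}\psi_j'(x).$$
This function has the required properties, because $\lambda t_j=t_{j-1}\circ f$. It also satisfies $\psi_{j-1}\circ f\ge\lambda(\psi_j-C_1)$ on $U^*$. Therefore
$$\psi_0\circ f^k\ge\lambda^ka\,t-C_1(\lambda+\dots+\lambda^k).$$
Lemma 3.1 gives $\psi_0\le t+C$. We conclude by dividing by $\lambda^k$. ∎

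On any compact subset of $M$, the functions $t_k$ are defined for large $k$ and are uniformly bounded. Let $G$ be the upper semicontinuous regularization of $\limsup_kt_k$. We use the same letter for its lift to $\Omega$.

**Corollary 3.3.** *The function $G$ is psh and negative, $\log(-G)$ is locally bounded, and $G\circ f=\lambda G$. The sets $\{s\le-G\le s'\}$ with $s>0$ are relatively compact in $M$. The sets $\{G<-s\}$ form a basis of punctured neighborhoods of $0$.*

*Proof.* The functional equation follows from $t_k\circ f=\lambda t_{k+1}$. Proposition 3.2 shows that $G\to-\infty$ at $0$, and that $\log(-G)$ is locally bounded on a punctured neighborhood of $0$. The functional equation extends the last property to $M$. Thus $-G$ is comparable to $\lambda^k$ on $F^k(p^{-1}K)$, and the remaining assertions follow from (3.1). ∎

### 3.3. Hyperbolicity

**Proposition 3.4.** *The manifold $\Omega$ is complete Kobayashi hyperbolic.*

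*Proof.* For large $s$, the function equal to $\max\{G,\|x\|^2-s\}$ on $U^*$ and to $G$ elsewhere is a bounded psh function on $M$. It is smooth and strictly psh at all points close enough to $0$. By Sibony's criterion [Si], the existence of such a function implies that the Kobayashi–Royden metric of $M$ dominates a Hermitian metric near each of these points.

This metric is preserved by $p$ and by $F$, and every $f$-orbit tends to $0$. So the same holds at every point of $\Omega$, and $\Omega$ is hyperbolic. It is complete because its isometry group acts cocompactly. ∎

It follows that closed Kobayashi balls in $\Omega$ are compact, and that $\operatorname{Aut}(\Omega)$ is a real Lie group acting properly [Ko, §5.4]. We also need a crude upper bound for the Kobayashi–Royden metric $\kappa_M$.

**Lemma 3.5.** *There is a constant $C$ such that $\kappa_M(\eta)\le C\|x\|^{-C}\|\eta\|$ for all $x\in U^*$ near $0$ and all $\eta\in T_xM$.*

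*Proof.* Choose holomorphic vector fields $\xi_1,\dots,\xi_r$ near $0\in\mathbb C^d$ that are tangent to $X$, vanish at $0$, and span the tangent bundle of $X^*$. Their $n\times n$ minors generate an $\mathfrak m$-primary ideal of $R$. We can therefore write $\eta=\sum a_i\xi_i(x)$ with $\|a\|\le C\|x\|^{-C}\|\eta\|$. The complex flow of $\sum a_i\xi_i$ through $x$ stays in $U^*$ for times of modulus less than $1/(C\|a\|)$. This disc gives the bound. ∎

## 4. A nilpotent group of automorphisms

### 4.1. Construction of the group

The discrete groups $\Gamma_k=F^{-k}\Gamma F^k$ increase with $k$, and $[\Gamma_{k+1}:\Gamma_k]=e$. Let $H$ be the closure of their union in $\operatorname{Aut}(\Omega)$. Let $N$ be its identity component, $\mathfrak n$ the Lie algebra of $N$, and $\Lambda=\Gamma\cap N$. The automorphism $F$ normalizes $H$ and $N$.

**Proposition 4.1.** *The group $H$ preserves $G$, the group $N$ is nilpotent, $\Lambda$ is cocompact in $N$, and $H=\Gamma N$. Moreover, there is an increasing sequence of lattices $\mathfrak L_k=(\operatorname{Ad}F)^{-k}\mathfrak L_0$ in $\mathfrak n$, with dense union, such that*
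$$\exp\mathfrak L_k\subset\Gamma_k,\qquad[\mathfrak L_k,\mathfrak L_k]\subset\mathfrak L_k,\qquad[\mathfrak L_k:\mathfrak L_0]=e^k.$$

*Proof.* Each $\Gamma_k$ preserves $G$. The map $\gamma\mapsto G\circ\gamma$ is continuous into $L^1_{\rm loc}$, and a psh function is determined by its class there. So $H$ preserves $G$. By Corollary 3.3 and properness, $\Gamma$ is cocompact in $H$. Since $N$ is open in $H$, the group $\Lambda$ is cocompact in $N$, and $\Gamma N$ has finite index in $H$.

Conjugation by $F$ maps $\Gamma N$ into itself and preserves its index, so it maps $\Gamma N$ onto itself. Hence $\Gamma_kN=\Gamma N$ for all $k$, and $H=\Gamma N$. It follows that $F\Lambda F^{-1}$ has index $e$ in $\Lambda$. Thus $|\det\operatorname{Ad}F|=e$ on $\mathfrak n$.

By the Zassenhaus lemma [Ra, Thm. 8.16], there is an open neighborhood $\mathcal U$ of the identity in $N$ such that each $\Gamma_k\cap\mathcal U$ lies in a connected nilpotent Lie subgroup. The groups generated by these sets increase with $k$, and they are nilpotent of class at most $\dim N$. Their union is dense in $N$, so $N$ is nilpotent.

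Finally, the preimage of $\Lambda$ in the universal cover of $N$ is a lattice. Let $\mathfrak L_0$ be given by (1.1) for this lattice. The union of the $\mathfrak L_k$ is dense because the union of the groups $\Gamma_k\cap N$ is dense in $N$. The other properties follow from (1.1) and the value of the determinant. ∎

### 4.2. Short vectors

We view elements of $\mathfrak n$ as holomorphic vector fields on $\Omega$. Fix $x\in\Omega$ and let $\mathfrak s=\{Y\in\mathfrak n:Y(x)=0\}$. The stabilizer of $x$ in $N$ is compact, so it lies in the maximal compact subgroup of $N$. This subgroup is a central torus, whose Lie algebra we denote by $\mathfrak t$.

The orbit $O=N\cdot x$ is therefore a Lie group, with Lie algebra $\bar{\mathfrak n}=\mathfrak n/\mathfrak s\cong T_xO$. Fix a Euclidean norm on $\bar{\mathfrak n}$, and let $\bar{\mathfrak L}_k$ be the image of $\mathfrak L_k$. Constants may now depend on $x$, but not on $k$.

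**Lemma 4.2.** *There is $c>0$ such that every nonzero element of $\bar{\mathfrak L}_k$ has norm at least $c\lambda^{-k}$. Moreover, $\bar{\mathfrak L}_k$ is a lattice of covolume $C\lambda^{-kn}$.*

*Proof.* For the first assertion we may assume that $k$ is large. Let $Y\in\mathfrak L_k$ have image of small norm $\epsilon>0$. Choose $Y'\in Y+\mathfrak s$ in a fixed complement of $\mathfrak s$. The complex flow $\Phi(\zeta)$ of $Y'$ through $x$ exists for $|\zeta|<r/\epsilon$ and stays in a compact set $B$, where $r$ and $B$ do not depend on $Y$ or $k$. The formula
$$\Phi(s+i\tau)=\exp(sY')\,\Phi(i\tau)$$
extends it holomorphically to the strip $|\operatorname{Im}\zeta|<r/\epsilon$.

Since $\mathfrak s$ is central and vanishes at $x$, we have $\Phi(\zeta+1)=\exp(Y)\Phi(\zeta)$ for real $\zeta$, and hence on the whole strip. As $\exp Y\in\Gamma_k$, the map $\Psi=p\circ F^k\circ\Phi$ is $1$-periodic. Also $G\circ\Psi\le\lambda^k\max_BG$, so $\Psi$ takes values in $U$ when $k$ is large. Its $j$-th Fourier coefficient thus has norm at most $\exp(-2\pi|j|r/\epsilon)$, and
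$$\|\Psi'(0)\|\le C\exp(-2\pi r/\epsilon).$$

On the other hand, $\kappa_M(\Psi'(0))=\kappa_\Omega(Y(x))\ge\epsilon/C$. Proposition 3.2 gives $\|\Psi(0)\|\ge\exp(-C\lambda^k)$. By Lemma 3.5,
$$\epsilon\le C\exp(C\lambda^k-2\pi r/\epsilon).$$
Since $\log(1/\epsilon)\le\pi r/\epsilon$ for small $\epsilon$, we obtain $\epsilon\ge c\lambda^{-k}$.

In particular, $\bar{\mathfrak L}_k$ is a lattice. The map $\operatorname{Ad}F$ has determinant $\pm1$ on $\mathfrak t$, because it induces an automorphism of a torus. It maps the lattice $\mathfrak L_0\cap\mathfrak t$ of $\mathfrak t$ into itself, hence onto itself. Thus $\mathfrak L_k\cap\mathfrak s=\mathfrak L_0\cap\mathfrak s$, and $[\bar{\mathfrak L}_k:\bar{\mathfrak L}_0]=e^k=\lambda^{kn}$. ∎

### 4.3. Structure of the group

Let $J$ be the complex structure of $\Omega$, and let $W=T_xO\cap JT_xO\subset\bar{\mathfrak n}$. Write
$$\dim_{\mathbb R}W=2g,\qquad\dim\bar{\mathfrak n}=m+2g.$$
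The complex span of $T_xO$ has dimension $m+g$, so $m+g\le n$. The pair $(W,J)$ defines the induced CR structure on $O$, which is left invariant. Its integrability means that $W^{0,1}$ is a subalgebra of $\bar{\mathfrak n}_{\mathbb C}$.

**Lemma 4.3.** *There is a linear form $\mu$ on $\bar{\mathfrak n}$ that vanishes on $W$ and satisfies $\mu([Y,JY])>0$ for all nonzero $Y\in W$.*

*Proof.* The function $G$ is constant on $O$. So for large $k$, the function $\rho=\|p\circ F^k\|^2$ is defined and strictly psh near $O$. It is $\Lambda$-invariant, so its restriction to $O$ attains a maximum at some point $x'$.

Put $\omega=-d\rho\circ J$, and view the elements of $\bar{\mathfrak n}$ as left invariant vector fields on $O$. For nonzero $Y\in W$,
$$0<d\omega(Y,JY)=Y^2\rho+(JY)^2\rho-\omega([Y,JY]).$$
At $x'$ the first two terms on the right are nonpositive, and $\omega$ vanishes on $W$. Take $\mu=-\omega_{x'}$. ∎

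**Proposition 4.4.** *The vector fields in $\mathfrak n$ span the tangent bundle of $\Omega$ over $\mathbb C$, and $\mathfrak s=0$. If $V$ is the center of $\mathfrak n$, then*
$$\mathfrak n=V\oplus W,\qquad[\mathfrak n,\mathfrak n]\subset V,\qquad[JY,JY']=[Y,Y']\quad\text{for }Y,Y'\in W.$$
*Finally, $|\det(\operatorname{Ad}F|_V)|=\lambda^m$.*

*Proof.* Let $Y_1,\dots,Y_{m+2g}\in\bar{\mathfrak L}_k$ be independent vectors realizing the successive minima. By Minkowski's second theorem and Lemma 4.2,
$$\prod_i|Y_i|\le C\lambda^{-kn}.\tag{4.1}$$
Since the lattices increase and have dense union, $\max_i|Y_i|\to0$ as $k\to\infty$.

By Lemma 4.3, the skew form $\beta=\mu([\cdot,\cdot])$ has rank at least $2g$. Expanding a nonzero principal Pfaffian of the matrix $(\beta(Y_i,Y_j))$, we find $g$ disjoint pairs $\{i,j\}$ with $[Y_i,Y_j]\ne0$. These brackets lie in $\bar{\mathfrak L}_k$, so each pair satisfies
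$$c\lambda^{-k}\le|[Y_i,Y_j]|\le C|Y_i||Y_j|.$$
Each of the $m$ unpaired vectors has norm at least $c\lambda^{-k}$. Hence the product in (4.1) is at least $C^{-1}\lambda^{-k(m+g)}$, which forces $m+g=n$. The same comparison then shows that each unpaired vector has norm at most $C\lambda^{-k}$.

The point $x$ was arbitrary, so $\mathfrak n$ spans the tangent bundle. An element of $\mathfrak s$ commutes with $\mathfrak n$, so its zero set is invariant under the complex flows of $\mathfrak n$. This zero set contains a neighborhood of $x$, and therefore $\mathfrak s=0$.

If $Y_i$ is unpaired, then for large $k$ and every $j$,
$$|[Y_i,Y_j]|\le C\lambda^{-k}|Y_j|<c\lambda^{-k}.$$
By Lemma 4.2 these brackets vanish, so $Y_i$ is central. Thus $\dim V\ge m$. Lemma 4.3 gives $V\cap W=0$, so $\mathfrak n=V\oplus W$. All successive minima of $\mathfrak L_k\cap V$ are comparable to $\lambda^{-k}$. Its covolume is thus comparable to $\lambda^{-km}$, which gives the determinant.

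The complex structure $J$ on $\mathfrak n/V\cong W$ is integrable, because $W^{0,1}$ is a subalgebra. The form $\beta$ descends to $\mathfrak n/V$, and it is closed by the Jacobi identity. It has type $(1,1)$ because $\mu$ vanishes on $W$, and it is positive. So the simply connected group with Lie algebra $\mathfrak n/V$ has a left invariant Kähler structure. It also has a lattice.

A compact Kähler nilmanifold is a torus [BG], so $[\mathfrak n,\mathfrak n]\subset V$. Finally,
$$[W^{0,1},W^{0,1}]\subset W^{0,1}\cap V_{\mathbb C}=0,$$
which is the identity $[JY,JY']=[Y,Y']$. ∎

## 5. Uniformization

In this section we prove Theorem B and the remaining implication of Theorem A.

### 5.1. The developing map

By Proposition 4.4,
$$Q(w,w')=\tfrac14\big([Jw,w']+i[w,w']\big)$$
is a Hermitian map $W\times W\to V_{\mathbb C}$, and $\mathfrak n$ is the Lie algebra of $N(Q)$.

**Proposition 5.1.** *We have $N=N(Q)$. The manifold $\Omega$ is $N$-equivariantly biholomorphic to $\{y\in\mathcal C\}\subset V_{\mathbb C}\times W$, where $\mathcal C\subset V$ is a convex open set containing no line.*

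*Proof.* The Lie algebra $\mathfrak n_{\mathbb C}$ acts transitively on $\Omega$ and on $V_{\mathbb C}\times W$. The isotropy subalgebras at $x$ and at $0$ are both $W^{0,1}$. Consider the leaf through $(x,0)$ of the diagonal action. It projects locally biholomorphically to both factors.

Every smooth path in $\Omega$ is an integral curve of a time-dependent element of $\mathfrak n_{\mathbb C}$. Such an element acts on $V_{\mathbb C}\times W$ by affine vector fields, so the path lifts to the leaf. Hence the leaf is a covering of the simply connected manifold $\Omega$. It is therefore the graph of a local biholomorphism
$$\operatorname{dev}\colon\Omega\to V_{\mathbb C}\times W,$$
which is equivariant for the universal cover $N(Q)$ of $N$. As $N(Q)$ acts freely on the target, $N=N(Q)$.

The closed submanifold $\Delta=\operatorname{dev}^{-1}(iV\times\{0\})$ meets each $N$-orbit exactly once, and $\Omega\cong N\times\Delta$. So $\Delta$ is connected, and $y\circ\operatorname{dev}\colon\Delta\to V$ is a local diffeomorphism. Call a path in $\Delta$ a *segment* if its image in $V$ is affinely parametrized.

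Let $\sigma\colon(-\epsilon,1+\epsilon)\to\Delta$ be a segment with velocity $u\in V$. Then $\tau+is\mapsto(\tau u,0)\cdot\sigma(s)$ is a holomorphic map from a strip to $\Omega$. So the Kobayashi diameter of $\sigma([0,1])$ is bounded in terms of $\epsilon$.

Fix $q_0\in\Delta$. The set of points joined to $q_0$ by a segment is open, and we claim that it is closed. Suppose that segments $\sigma_j$ join $q_0$ to points $q_j\to q$. Their velocities are bounded, so they extend by a uniform $\epsilon$ beyond both ends. By completeness they stay in a compact set, and a subsequence converges to a segment from $q_0$ to $q$.

Thus any two points of $\Delta$ are joined by a segment. It follows that $\Delta\to V$ is injective, with convex image $\mathcal C$. A line in $\mathcal C$ would give an entire curve in $\Omega$. ∎

### 5.2. The cone

From now on we identify $\Omega$ with $\{y\in\mathcal C\}$.

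**Lemma 5.2.** *An automorphism $\varphi$ of $\Omega$ that normalizes $N$ is the composition of an element of $N$ with a map $(z,w)\mapsto(l_Vz+iu,\ l_Ww)$. Here $u\in V$, $l_V\in GL(V)$, $l_W\in GL(W)$, and $l_VQ(w,w)=Q(l_Ww,l_Ww)$.*

*Proof.* The map $\varphi$ normalizes the center $V$, on which it acts by some $l_V\in GL(V)$. The fibers of $\Omega\to W$ are nonempty and connected. So
$$\varphi(z,w)=(l_Vz+P(w),\ S(w))$$
with $P$ and $S$ entire. The map $S$ normalizes the translations of $W$, so it is affine. After composing with an element of $N$, we may assume that $S=l_W$ is linear. Then
$$y\circ\varphi-l_Vy=\operatorname{Im}P(w)+l_VQ(w,w)-Q(l_Ww,l_Ww).$$
This function is $N$-invariant and depends only on $w$, so it is constant. Applying $\partial\bar\partial$ gives the identity for $Q$. Then $P$ is constant, and its real part can be absorbed into $N$. ∎

**Proposition 5.3.** *After a translation in $z$, the domain $\Omega$ is a Siegel domain $D$, and $H$ and $F$ lie in $N\rtimes L$. The group $\Gamma$ is a cusp group, $h\circ F=\lambda h$, and $(X,x_0)$ is the associated Siegel cusp.*

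*Proof.* Let $E$ be the group generated by $H$ and $F$. It multiplies $G$ by a character with values in $\lambda^{\mathbb Z}$ and kernel $H$. So $E$ is closed in $\operatorname{Aut}(\Omega)$, with identity component $N$. The discrete group $E/N$ acts on $\mathcal C=N\backslash\Omega$ properly and cocompactly. By Lemma 5.2 it acts by affine maps.

Vey's theorem [Ve] states that a convex open set which contains no line, and has compact quotient by a discrete group of affine automorphisms, is a cone. Translate the apex of $\mathcal C$ to $0$. Every affine automorphism of $\mathcal C$ fixes the apex, so $u=0$ in Lemma 5.2.

Let $w_0\ne0$ and $q=Q(w_0,w_0)$. By Lemma 4.3, $q\ne0$. Suppose that $q\notin\overline{\mathcal C}$. A ray in direction $q$ starting in $\mathcal C$ then leaves $\mathcal C$. So there are $y_0\in\partial\mathcal C$ and $s_0>0$ with $y_0-sq\in\mathcal C$ for $0<s<2s_0$. For $0<\epsilon<s_0$, the discs
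$$\zeta\mapsto\big(i(y_0-\epsilon q),\ \zeta w_0\big),\qquad|\zeta|^2<s_0,$$
lie in $\Omega$. As $\epsilon\to0$, their centers tend to $\partial\Omega$, while their values at a fixed $\zeta\ne0$ converge in $\Omega$. This contradicts completeness. Hence $\Omega$ is a Siegel domain, and $E\subset N\rtimes L$.

By Proposition 4.4, $h\circ F=\lambda h$. The locally bounded function $\log(-G/h)$ is invariant under $\Gamma$ and $F$, so it is bounded by (3.1). Corollary 3.3 now shows that $\Gamma\backslash\{h=1\}$ is compact, and that $x\to x_0$ corresponds to $h\to\infty$. ∎

### 5.3. Rationality

The following proposition completes the proofs of Theorems A and B.

**Proposition 5.4.** *After conjugation by an element of $N$, the cusp group $\Gamma$ is rational.*

*Proof.* Let $\Gamma'$ and $l_F$ be the images of $\Gamma$ and $F$ in $L$. Since $H=\Gamma N$, the group $\Gamma'$ is discrete and normalized by $l_F$. It is also finitely generated.

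The element $l=\delta_{\lambda^{-1/2}}l_F$ preserves $h$. The group $L$ acts properly on $\mathcal C$, and $\Gamma'$ acts cocompactly on $\{h=1\}\subset\mathcal C$. So there are $\gamma_k\in\Gamma'$ such that the elements $s_k=\gamma_kl^k$ stay in a compact subset of $L$. They induce only finitely many automorphisms of $\Gamma'$. We can therefore find $j<k$, with $k-j$ arbitrarily large, such that $s_ks_j^{-1}$ centralizes $\Gamma'$.

For a suitable $\gamma\in\Gamma$, the image of $S=\gamma F^{k-j}$ in $L$ is
$$(S_V,S_W)=\delta_{\lambda^{(k-j)/2}}\,s_ks_j^{-1}.$$
It centralizes $\Gamma'$, and $S\Gamma S^{-1}\subset\Gamma$. The moduli of the eigenvalues of $S_V$ and $S_W$ are comparable to $\lambda^{k-j}$ and $\lambda^{(k-j)/2}$ respectively. For large $k-j$, these two maps have no common eigenvalue, and neither has the eigenvalue $1$. Solving first in $W$ and then in $V$, we can conjugate by an element of $N$ so that $S\in L$.

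Now $(S_V,S_W)$ preserves $N_{\mathbb Q}$, and the center $V$ is rational. So the characteristic polynomials $\chi_V$ and $\chi_W$ have rational coefficients. They are coprime, so $W=\ker\chi_W(S)$ is rational too.

Finally, let $\gamma=(a,b)l'\in\Gamma$. Then $\Lambda$ contains
$$S\gamma S^{-1}\gamma^{-1}=\big((S_V-1)a-2\operatorname{Im}Q(S_Wb,b),\ (S_W-1)b\big).$$
Hence $b$ is rational, and then so is $a$. ∎

## 6. Examples and remarks

### 6.1. Cusps of small dimension

Let $\Gamma$ be a rational cusp group of type $(m,g)$, with image $\Gamma'$ in $L$.

If $m=1$, then $\Gamma'$ is finite. The quotient $\Lambda\backslash D$ is the punctured disc bundle of a negative line bundle on a compact torus covered by $W$. So the singularity is a finite quotient of a cone over an abelian variety.

If $g=0$, the translation parts of the finitely generated group $\Gamma$ lie in $\frac1q\Lambda$ for some integer $q$. By Selberg's lemma, $\Gamma$ then has a subgroup of finite index of the form $\Lambda\rtimes\Gamma''$, with $\Gamma''\subset L$ torsion free. This subgroup defines a cusp in the sense of [Ts].

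*Proof of Theorem D.* It remains to exclude the type $(2,1)$. In that case $\mathcal C$ is a quadrant and $Q(w,w)=|w|^2q$ with $q\ne0$. Each $l\in\Gamma'$ preserves a lattice in $W=\mathbb C$, so $|l_W|=1$ and $l_Vq=q$. On a subgroup of index at most two, $l_V$ is diagonal with determinant $1$. As it fixes $q$, it is the identity. This contradicts the cocompactness of $\Gamma'$ on $\{h=1\}\subset\mathcal C$. ∎

The type $(2,2)$ does occur. Take a neat arithmetic subgroup of an isotropic group $SU(2,1)$ over a real quadratic field, acting on a product of two balls. The boundary points of the Baily–Borel compactification [BB] of the quotient are rational Siegel cusps of this type.

### 6.2. Finite germs on surface cusps

The cusp attached to $(\mathfrak a,\varepsilon)$ is the Siegel cusp of $\Gamma=\mathfrak a\rtimes\langle\varepsilon\rangle$ acting on $\mathbb H^2$. Its circle of valuations is the set of rays of the positive quadrant modulo $\varepsilon$; see [GR, Appendix].

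*Proof of Theorem E.* A cusp is not a quotient singularity, so $f$ is unramified by [Fa]. Theorem B gives a uniformization, with a cusp group $\Gamma_1\cong\Gamma$, in which $f$ is affine. Its type is $(2,0)$, because $\Gamma$ is not virtually nilpotent.

The translations form the maximal nilpotent normal subgroup of $\Gamma_1$. So the image of $\Gamma_1$ in $L$ is infinite cyclic, generated by a diagonal matrix without eigenvalue $1$. After a real translation and a diagonal change of coordinates, $\Gamma_1$ is the group attached to some pair $(\mathfrak a_1,\varepsilon_1)$. The resolution cycle determines this group up to totally positive scaling and exchange of the coordinates [Hi, §2]. We may thus assume that $\Gamma_1=\Gamma$.

Write $F(z)=l_Vz+b$. The action on the circle is induced by $l_V$, so $l_V$ is diagonal. Since $l_V\mathfrak a\subset\mathfrak a$, it is multiplication by a totally positive $\alpha$. The condition $F\varepsilon F^{-1}\in\Gamma$ says that $(\varepsilon-1)b\in\mathfrak a$. Thus $f$ is conjugate to $f_{\alpha,b}$.

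Translations by $(\varepsilon-1)^{-1}\mathfrak a$ normalize $\Gamma$. If the self-map $\tau\mapsto\alpha\tau+b$ of $T$ has a fixed point, such a translation conjugates $f_{\alpha,b}$ to $f_{\alpha,0}$. A fixed point exists exactly when $b\in(\alpha-1)T$. Some iterate always has one, since $T$ is finite.

For the converse, the elements of $\Gamma$ with linear part $\varepsilon$ are the maps
$$z\mapsto\varepsilon(z-\tau)+\tau,\qquad\tau\in(\varepsilon-1)^{-1}\mathfrak a.$$
Their conjugacy classes are indexed by $T$, and $f_{\alpha,b}$ acts on them by $\tau\mapsto\alpha\tau+b$. Every $f_{\beta,0}$ fixes a conjugacy class that maps to a generator of $\Gamma/\mathfrak a$, and this property is invariant under conjugacy of germs. So if $f_{\alpha,b}$ is conjugate to some $f_{\beta,0}$, then $b\in(\alpha-1)T$.

For the cusp of [GR, §9.7] we have $\mathfrak a=\mathbb Z[\sqrt2]$, $\varepsilon=3+2\sqrt2$ and $T\cong(\mathbb Z/2)^2$. For $b\ne0$, the germ $f_{3,b}$ is not conjugate to any $f_{\beta,0}$. ∎

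### 6.3. Ramified germs

The construction of $\Omega$ requires $f$ to be a covering of the punctured germ, so it does not apply when $R_f\ne0$. Toric singularities and quotient singularities both carry ramified germs. The remaining part of the classification is a local form of the conjecture on polarized endomorphisms of klt varieties recalled in [MYY].

**Question 6.1.** *Is every normal isolated singularity that carries a finite germ with $R_f\ne0$ a finite quotient of a toric singularity?*
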